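\documentclass{amsart}

\usepackage{amssymb, amsmath}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\zpi}{\mathbb{Z}[\tfrac{1}{p}]}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}

\newtheorem{theo}{Theorem}[section]
\newtheorem*{theoUn}{Theorem}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{Vanishing of negative $K$-theory, one fraction at a time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that the Bass-Thomason-Trobaugh groups $K_n(X)$ of a noetherian scheme $X$ are zero for $n < -\dim X$. This contains Kelly's theorem on $K_n(X) \otimes \zpi$, and was first proved by Kerz, Strunk, and Tamme. We show with Zorn's lemma that a nonzero class would survive on a valuation ring. No alterations, flattening, cdh or pro-cdh descent, homotopy $K$-theory, or derived schemes are used.
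\end{abstract}

\maketitle

\section{Introduction}

Weibel's question \cite[2.9]{Wei80} is whether the $K$-groups of a noetherian scheme of dimension $d$ vanish in degrees below $-d$. For varieties, this was proved in characteristic zero in \cite{CHSW}, and in positive characteristic, subject to strong resolution of singularities, in \cite{GH10}. Kelly \cite[Theorem 3.5]{Kel14} proved the vanishing after inverting $p$ for quasi-excellent noetherian schemes on which the prime $p$ is nilpotent. He used Gabber's theorem on alterations and Cisinski's cdh descent theorem for homotopy $K$-theory \cite{Cis13}.

Kerz and Strunk \cite{KS17} replaced the alterations with Raynaud-Gruson flattening, and Kelly and Morrow \cite{KM21} replaced them with valuation rings. Both arguments need cdh descent, which is reproved for $K[\tfrac1p]$ in \cite{KM21} by means of perfect schemes. The integral statement is due to Kerz, Strunk, and Tamme \cite[Theorem B(i)]{KST18}, who combine flattening with pro-cdh descent. A shorter route to it is sketched in \cite{Ker18} and extended in \cite{KST26}; this still passes through flattening and derived blow-ups.

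We prove the following without any of these tools.

\begin{theoUn}[\ref{theo:main}]
If $X$ is a noetherian scheme, then $K_n(X) = 0$ for all $n < -\dim X$. In particular, $K_n(X) \otimes \zpi = 0$ in this range when $X$ is quasi-excellent and $p$ is a prime nilpotent on $X$.
\end{theoUn}

Here is the argument. We use induction on the dimension $d$, and fix $n < -d$. By the Mayer-Vietoris sequences and the inductive hypothesis, a class in $K_n$ is zero once it is zero on the integral components of the members of an affine open covering. So consider a class $\alpha \neq 0$ on a domain $A$, and a nonzero fraction $a/b$. The hypersurface $Y \subset \PP^1_A$ with equation $bT_1 = aT_0$ has dimension at most $d$, and pullback to $Y$ is injective because $R\Gamma(Y, \OO_Y) = A$. Thus $\alpha$ survives on a component of one of the two charts of $Y$. By induction it dies on the components lying over $A/a$ or $A/b$, so \emph{it survives on $A[a/b]$ or on $A[b/a]$}. A maximal subring of $\Frac A$ on which $\alpha$ survives is therefore a valuation ring. But valuation rings have no negative $K$-theory, by Hilbert's syzygy theorem.

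The plan of showing by induction on the dimension that a class survives birational modification is that of \cite{KS17}, and the vanishing for valuation rings is \cite[Theorem 1.3(iii)]{KM21}; we include a direct proof of the latter. Zorn's lemma is used as in Chevalley's extension theorem. What we add is the observation that one fraction at a time is enough, and that one fraction requires no descent theorem for blow-ups (Proposition~\ref{prop:fraction}). The properties of negative $K$-groups that we take from the literature all come from \cite{Bas68} and \cite{TT90}, and are listed at the start of Section~\ref{sec:vanishing}.

\section{Fractions and valuation rings} \label{sec:fractions}

Rings are commutative, and schemes are quasi-compact and quasi-separated. The empty scheme has dimension $-\infty$, and fields count as valuation rings. The only $K$-group in this section is $K_0$, the Grothendieck group of perfect complexes. For a ring, it is also the Grothendieck group of finitely generated projective modules.

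\begin{defi} \label{defi:Y}
Let $a, b$ be nonzero elements of a noetherian domain $A$. The \emph{hypersurface of $(a, b)$} is the closed subscheme $Y \subset \PP^1_A$ defined by $bT_1 - aT_0$. We write $q: Y \to \Spec A$ for the projection. The two standard affine charts of $Y$ are the spectra of
\[ R_{a,b} = A[x]/(bx - a) \qquad \textrm{and} \qquad R_{b,a} = A[y]/(ay - b). \]
\end{defi}

\begin{rema}
The scheme $Y$ is the pullback, along $(a,b): \Spec A \to \mathbb{A}^2_\ZZ$, of the blow-up of the origin. It is the two-element case of the derived blow-up of \cite[Section 3]{KST18}, which over a domain happens to be an ordinary scheme. Reduction to blow-ups of two-generated ideals also occurs in \cite{BS17}, and pullbacks of smooth blow-ups are related to valuation rings in \cite[Section 4]{Kel24}. We need none of these results.
\end{rema}

\begin{lemm} \label{lemm:Y}
With the notation of Definition~\ref{defi:Y}, the following hold.
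\begin{enumerate}
 \item The scheme $Y$, and every finitely generated $A$-subalgebra of $\Frac A$, have dimension at most $\dim A$.
 \item For each prime $\p$ of $R_{a,b}$, the map $A \to R_{a,b}/\p$ factors through $A/b$ or through the subring $A[a/b]$ of $\Frac A$.
 \item The map $q^*: K_0(A) \to K_0(Y)$ is injective.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) The ring $A[x]$ is a domain of dimension $\dim A + 1$ and $bx - a \neq 0$, so $\dim R_{a,b} \leq \dim A$. The same holds for the other chart. As $A[a/b]$ is a quotient of $R_{a,b}$, we also have $\dim A[a/b] \leq \dim A$. For a general subalgebra, adjoin the generators one by one.

(2) If $b \in \p$, the map factors through $A/b$. Suppose that $b \notin \p$. Since $R_{a,b}[1/b] = A[1/b]$, every element of the kernel of the surjection $R_{a,b} \to A[a/b]$ is killed by a power of $b$, and hence lies in $\p$. So $R_{a,b}/\p$ is a quotient of $A[a/b]$.

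(3) As $\PP^1_A$ is integral, multiplication by $bT_1 - aT_0$ gives an exact sequence
\[ 0 \to \OO_{\PP^1_A}(-1) \to \OO_{\PP^1_A} \to \OO_Y \to 0. \]
In particular $Y$ is an effective Cartier divisor in $\PP^1_A$, so $q$ is projective and perfect. Derived pushforward along such a morphism preserves perfect complexes \cite[2.5.4]{TT90}, so it induces $q_*: K_0(Y) \to K_0(A)$. Now $R\Gamma(\PP^1_A, \OO(-1)) = 0$ and $R\Gamma(\PP^1_A, \OO) = A$, whence $R\Gamma(Y, \OO_Y) = A$. Therefore $R\Gamma(Y, q^*P) \cong P$ for every finitely generated projective $A$-module $P$, and $q_*q^*$ is the identity.
\end{proof}

The next lemma is all that we need to know about valuation rings. The method, which is to lift from the residue field one degree at a time, is classical (cf.\ \cite{Nag66}).

\begin{lemm} \label{lemm:syzygy}
Let $V$ be a valuation ring and $L = V[t_1^{\pm 1}, \dots, t_m^{\pm 1}]$. Then $K_0(L)$ is generated by $[L]$.
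\end{lemm}

\begin{proof}
Give $S = V[T_0, \dots, T_m]$ its usual grading. Let $k$ be the residue field of $V$, and write $\overline{M} = M \otimes_V k$. By a \emph{resolution} we mean a resolution of finite length by finitely generated graded free modules.

Let $M$ be a graded $S$-module whose homogeneous pieces are finite free $V$-modules. We claim that if $\overline{M}$ has a resolution over $\overline{S}$, say of length $\ell$, then $M$ has one over $S$. Indeed, lift the first map $\overline{F} \to \overline{M}$ of the resolution to a graded map $F \to M$, with $F$ finitely generated and graded free. In each degree this map is surjective by Nakayama's lemma, and so it splits over $V$. Hence its kernel $N$ again has finite free pieces, and $\overline{N} = \ker(\overline{F} \to \overline{M})$. If $\ell = 0$, then $\overline{N} = 0$ and so $N = 0$. Otherwise $\overline{N}$ has a resolution of length $\ell - 1$, and the claim follows by induction.

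Put $S' = S[(T_0 \cdots T_m)^{-1}]$. Setting $t_i = T_i/T_0$ identifies $S'$ with $L[T_0^{\pm 1}]$, with $L$ in degree zero. Let $P$ be a finitely generated projective $L$-module, and let $M \subset P \otimes_L S'$ be the graded $S$-submodule generated by a finite set of generators of $P$. Then $M \otimes_S S' = P \otimes_L S'$. The pieces of $M$ are finitely generated torsion free $V$-modules, so they are free, $V$ being a valuation ring. By Hilbert's syzygy theorem, the finitely generated graded $k[T_0, \dots, T_m]$-module $\overline{M}$ has a resolution. By the claim, so does $M$. Tensoring it with $S'$ and taking the part of degree zero gives a finite resolution of $P$ by finite free $L$-modules. Thus $[P]$ is a multiple of $[L]$.
\end{proof}

\section{Vanishing of negative $K$-groups} \label{sec:vanishing}

We write $K_n$ for the groups denoted $K_n^B$ in \cite[6.4]{TT90}. For affine schemes and $n < 0$ these are the groups of Bass. The pullback of a class $\alpha$ to a scheme or ring $T$ is written $\alpha|_T$. We use four standard facts.

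\begin{enumerate}
 \item[(K1)] \emph{The fundamental theorem} (\cite[6.6]{TT90}, applied $m$ times). For $m \geq 1$ there is a surjection
 \[ K_0(X[t_1^{\pm 1}, \dots, t_m^{\pm 1}]) \to K_{-m}(X) \]
 which kills $[\OO]$. It is natural in $X$ and has a natural additive section.

 \item[(K2)] \emph{Continuity} \cite[7.2]{TT90}. The functor $K_n$ takes cofiltered limits of schemes with affine transition maps to colimits. In particular, it commutes with filtered colimits of rings.

 \item[(K3)] \emph{Mayer-Vietoris for open subschemes} \cite[8.1]{TT90}. For open subschemes $U, W$ of a noetherian scheme there is a natural exact sequence
 \[ K_{n+1}(U \cap W) \stackrel{\partial}{\to} K_n(U \cup W) \to K_n(U) \oplus K_n(W). \]

 \item[(K4)] \emph{Mayer-Vietoris for ideals} (\cite[XII.8.3]{Bas68}, or \cite[III.4.3]{Wei13}). For ideals $I, J$ of a ring $R$ and $n < 0$ there is an exact sequence
 \[ K_{n+1}(R/(I + J)) \to K_n(R/(I \cap J)) \to K_n(R/I) \oplus K_n(R/J). \]
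\end{enumerate}
Recall also that $K_0(R) \cong K_0(R/I)$ when $I$ is nilpotent \cite[II.2.2]{Wei13}. By (K1), the same is true of $K_n$ for $n < 0$.

We first carry the results of Section~\ref{sec:fractions} over to negative degrees.

\begin{lemm} \label{lemm:negative}
Let $n < 0$.
\begin{enumerate}
 \item With the notation of Definition~\ref{defi:Y}, $q^*: K_n(A) \to K_n(Y)$ is injective.
 \item If $V$ is a valuation ring, then $K_n(V) = 0$.
\end{enumerate}
\end{lemm}

\begin{proof}
Put $m = -n$. For (1), apply Lemma~\ref{lemm:Y}(3) to the elements $a, b$ of the noetherian domain $A[t_1^{\pm 1}, \dots, t_m^{\pm 1}]$. Their hypersurface is $Y[t_1^{\pm 1}, \dots, t_m^{\pm 1}]$, so the natural section in (K1) gives the result. For (2), combine Lemma~\ref{lemm:syzygy} with the surjection in (K1).
\end{proof}

For $d \geq 0$, our inductive hypothesis will be the following statement.
\begin{equation} \tag{$H_d$}
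K_i(Z) = 0 \textrm{ for all } i \leq -d \textrm{ and all noetherian schemes } Z \textrm{ with } \dim Z < d.
\end{equation}
If $n < -d$, it applies to both $i = n$ and $i = n + 1$. In the next lemma it disposes of the left-hand terms of (K3) and (K4). The first part follows an argument of Brown and Gersten \cite{BG73}.

\begin{lemm} \label{lemm:detect}
Assume $(H_d)$. Let $X$ be a noetherian scheme of dimension at most $d$, let $n < -d$, and let $\alpha \in K_n(X)$.
\begin{enumerate}
 \item If $\alpha$ vanishes on each member of an open covering of $X$, then $\alpha = 0$.
 \item If $X = \Spec R$ and $\alpha|_{R/\p} = 0$ for each minimal prime $\p$, then $\alpha = 0$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) As $X$ is noetherian, there is a maximal open $U$ with $\alpha|_U = 0$. Suppose that some point $x$ is not in $U$, and choose an affine open neighbourhood $W$ of $x$ with $\alpha|_W = 0$. By (K3), $\alpha|_{U \cup W} = \partial \beta$ for some $\beta \in K_{n+1}(U \cap W)$. As $W'$ runs over the affine open neighbourhoods of $x$ in $W$, the schemes $U \cap W'$ have affine transition maps, and their limit is $Z = U \times_X \Spec \OO_{X,x}$. This is an open subscheme of $\Spec \OO_{X,x}$ which misses the closed point, so $\dim Z < d$, and $K_{n+1}(Z) = 0$ by $(H_d)$. By (K2), $\beta|_{U \cap W'} = 0$ for some $W'$. Then $\alpha|_{U \cup W'} = \partial(\beta|_{U \cap W'}) = 0$, contrary to the maximality of $U$.

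(2) We may assume $R \neq 0$. Let $\p_1, \dots, \p_r$ be the minimal primes, and put $I_j = \p_1 \cap \dots \cap \p_j$. For $j \geq 2$ we have $I_{j-1} \not\subset \p_j$, so $R/(I_{j-1} + \p_j)$ is a proper quotient of the domain $R/\p_j$ and has dimension less than $d$. By $(H_d)$ and (K4), the map
\[ K_n(R/I_j) \to K_n(R/I_{j-1}) \oplus K_n(R/\p_j) \]
is injective. Induction on $j$ gives $\alpha|_{R/I_r} = 0$. Since $I_r$ is nilpotent, $\alpha = 0$.
\end{proof}

The following proposition takes the place of descent for blow-ups.

\begin{prop} \label{prop:fraction}
Assume $(H_d)$. Let $A$ be a noetherian domain of dimension at most $d$, let $f \in \Frac A$ be nonzero, and let $n < -d$. Then
\[ K_n(A) \to K_n(A[f]) \oplus K_n(A[f^{-1}]) \]
is injective.
\end{prop}

\begin{proof}
Let $\alpha$ be in the kernel. Write $f = a/b$ with $a, b \in A$, and let $Y$ be the hypersurface of $(a, b)$. By Lemma~\ref{lemm:Y}(1), $\dim Y \leq d$, so Lemma~\ref{lemm:detect} applies to $Y$ and to its charts.

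The class $\alpha$ vanishes on $A[a/b]$ by assumption, and on $A/b$ by $(H_d)$. By Lemma~\ref{lemm:Y}(2) it vanishes on $R_{a,b}/\p$ for every prime $\p$, and hence on $R_{a,b}$ by Lemma~\ref{lemm:detect}(2). Exchanging $a$ and $b$, it vanishes on $R_{b,a}$ as well. So $q^*\alpha = 0$ by Lemma~\ref{lemm:detect}(1), and $\alpha = 0$ by Lemma~\ref{lemm:negative}(1).
\end{proof}

\begin{theo} \label{theo:main}
If $X$ is a noetherian scheme, then $K_n(X) = 0$ for all $n < -\dim X$. In particular, $K_n(X) \otimes \zpi = 0$ in this range when $X$ is quasi-excellent and $p$ is a prime nilpotent on $X$.
\end{theo}

\begin{proof}
There is nothing to prove if $\dim X = \infty$, so it is enough to prove $(H_d)$ for all $d \geq 0$. The statement $(H_0)$ concerns only the empty scheme, whose $K$-groups are zero. Assume that $(H_d)$ holds and $(H_{d+1})$ fails. Then there is a nonzero class $\alpha \in K_n(X)$ with $X$ noetherian, $\dim X \leq d$, and $n < -d$. By the two parts of Lemma~\ref{lemm:detect}, we may take $X = \Spec A$ with $A$ a domain. Let $F = \Frac A$.

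Consider the rings $B$ with $A \subset B \subset F$ and $\alpha|_B \neq 0$. The ring $A$ is one of them, and by (K2) so is the union of any nonempty chain of them. By Zorn's lemma there is a maximal one, $V$. As $K_n(V) \neq 0$, Lemma~\ref{lemm:negative}(2) shows that $V$ is not a valuation ring. So there is a nonzero $f \in F$ such that neither $f$ nor $f^{-1}$ lies in $V$. By maximality, $\alpha$ vanishes on $V[f]$ and on $V[f^{-1}]$.

These two rings are the filtered unions of the rings $B[f]$ and $B[f^{-1}]$ respectively, where $B$ runs over the finitely generated $A$-subalgebras of $V$. By (K2) we can choose one such $B$ with
\[ \alpha|_{B[f]} = 0 \qquad \textrm{and} \qquad \alpha|_{B[f^{-1}]} = 0. \]
Now $B$ is a noetherian domain with fraction field $F$, and $\dim B \leq d$ by Lemma~\ref{lemm:Y}(1). Proposition~\ref{prop:fraction} gives $\alpha|_B = 0$. Hence $\alpha|_V = 0$, a contradiction.
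\end{proof}

\end{document}
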